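\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\stY}{\mathcal{Y}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\RR}{\mathsf{R}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Refl}{Ref}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
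\newtheorem{remark}[theorem]{Remark}

\title{Birational models with finitely generated Cox rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which birational classes of complex varieties contain a Mori dream space. In every dimension at least two, we find smooth simply connected projective varieties that receive no non-constant rational map from a Mori dream space, nor from any normal algebraic stack with only constant functions and a finitely generated Cox ring.

\noindent
In the opposite direction, we prove that every rationally connected threefold is birational to a Mori dream space of Picard number one. This answers a question of Krylov in dimension three. The construction also applies to conic bundles and to certain Fano fibrations of arbitrary dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal projective variety over $\CC$ with finitely generated class group. Its \emph{Cox ring} is
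\[
\RR(X)=\bigoplus_{[D]\in\Cl(X)}H^0(X,\OO_X(D)),
\]
and $X$ is a \emph{Mori dream space} if it is $\QQ$-factorial and this ring is finitely generated. By Hu and Keel \cite{HK}, the minimal model program can then be run for every divisor on $X$. Finite generation is easily destroyed by a blow-up, so many varieties fail to be Mori dream spaces only because the model has been badly chosen.

This article asks whether a good model can always be found: \emph{is every smooth projective variety with $H^1(X,\OO_X)=0$ birational to a Mori dream space?} The vanishing is necessary, because it is equivalent to finite generation of the class group. Our first result gives a negative answer in a strong form, which includes the Cox rings of stacks constructed by Hochenegger, Martinengo and Tonini \cite{HMT}; see Theorem~\ref{thm:nonexistence}.

\begin{maintheorem}\label{main:no}
Let $n\geq2$ and let $X\subset\PP^n\times\PP^n$ be a very general complete intersection of $n$ hypersurfaces of bidegrees $(a_i,a_i)$, with all $a_i$ sufficiently large. Then $X$ is a smooth simply connected $n$-fold, and every rational map from a Mori dream space to $X$ is constant.

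More generally, let $\stY$ be an irreducible normal algebraic stack of finite type over $\CC$ with $H^0(\OO_\stY)=\CC$. If there is a non-constant rational map $\stY\dashrightarrow X$, then the Cox ring of $\stY$ is not finitely generated.
\end{maintheorem}

Thus neither $X$ nor any variety dominating it is birational to a Mori dream space, whatever singularities are allowed.

For rationally connected varieties the question was posed by Krylov \cite[Rem.~5.7]{Krylov}; see also \cite[Question~1.1]{FM}. Here we obtain a positive answer in the first non-trivial dimension; see Theorem~\ref{thm:threefolds}. We say that a normal projective variety has \emph{class rank one} if its class group is finitely generated of rank one. Such varieties are exactly the Mori dream spaces of Picard number one.

\begin{maintheorem}\label{main:three}
Every rationally connected threefold is birational to a variety of class rank one, and hence to a Mori dream space.
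\end{maintheorem}

Most steps of the proof work in any dimension; see Propositions~\ref{prop:conic} and~\ref{prop:double} and Corollary~\ref{cor:ottem}.

\begin{maintheorem}\label{main:higher}
Each of the following is birational to a variety of class rank one:
\begin{enumerate}
\item a conic bundle over a base that is itself birational to a variety of class rank one, such as a rational variety or a rationally connected threefold;
\item a fibration over $\PP^1$ whose generic fibre has Picard number one and is a smooth double cover of $\PP^r$ branched in degree at most $2r$;
\item a smooth hypersurface of bidegree $(d,e)$ in $\PP^1\times\PP^n$, where $n\geq3$, $d\geq1$ and $2\leq e\leq n$.
\end{enumerate}
\end{maintheorem}

Some bound on $e$ is needed in (3). A very general hypersurface of bidegree $(a,a)$ with $a\gg0$ is not even dominated by a Mori dream space, again by Theorem~\ref{thm:nonexistence}.

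Theorem~\ref{main:no} rests on a property of curves. A finitely generated Cox ring produces complete curves on which two given line bundles become proportional, and these curves can be carried along any rational map. On the other hand, Nori's connectivity theorem \cite{Nori} implies that the two hyperplane classes of $X$ stay independent in the Picard group of \emph{every} curve mapping non-trivially to $X$.

The models in Theorems~\ref{main:three} and~\ref{main:higher} are finite covers of weighted projective spaces. To keep the class group small, we must prevent certain divisors from splitting in the cover. For a fibration over $\PP^1$ we achieve this by replacing finitely many fibres with totally ramified ones.

Earlier results on the question all restrict the singularities of the model. Varieties of Fano type that are $\QQ$-factorial are Mori dream spaces \cite{BCHM}, but Krylov \cite{Krylov} found rationally connected varieties of every dimension at least three that are not birational to a variety of Fano type. Koll\'ar \cite{KollarCY} gave further examples among conic bundles. Ottem \cite{Ottem} showed that a very general hypersurface of bidegree $(d,e)$ in $\PP^1\times\PP^n$ is not a Mori dream space for $d\geq n+1$ and $e\geq2$. From this, Fontanari and Martinelli \cite{FM} obtained rationally connected hypersurfaces, with $e=n\geq11$, that are not birational to a Mori dream space with \emph{terminal} singularities. By Theorems~\ref{main:three} and~\ref{main:higher}, the examples of Krylov and of Fontanari and Martinelli do have Mori dream models. We know of no earlier variety with $H^1(\OO)=0$ that was shown to have none. Krylov's question remains open in dimension at least four outside the cases of Theorem~\ref{main:higher}.

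Several of our tools are classical. The spreading argument in Proposition~\ref{prop:nori} is the usual way of applying Nori's theorem to cycles. Compactifications by degree functions are studied systematically in \cite{Mondal}. Lines of maximal contact with a Fano hypersurface go back to Roitman \cite{Roitman}, and the reduction of cubic forms that we use is due to Corti \cite{Corti} and Koll\'ar \cite{KollarPoly}.

In Section~\ref{sec:curves} we extract curves from a finitely generated Cox ring, and in Section~\ref{sec:non} we deduce Theorem~\ref{main:no}. Section~\ref{sec:existence} contains the criteria for a model of class rank one, the key one being Proposition~\ref{prop:key}. They are applied to rationally connected varieties in Section~\ref{sec:applications}.

\section{Cox rings and complete curves}\label{sec:curves}

We work over $\CC$. In this section we fix the terminology and prove the consequence of finite generation on which Theorem~\ref{main:no} is based.

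\subsection{Finitely generated Cox rings}

Let $\stY$ be an irreducible normal algebraic stack of finite type over $\CC$ with $H^0(\OO_\stY)=\CC$. Let $\Refl_1(\stY)$ be its group of reflexive sheaves of rank one. By \cite[\S3.2]{HMT} there is a Cox ring
\[
\RR(\stY)=\bigoplus_{\lambda\in\Refl_1(\stY)}H^0(\stY,\cL_\lambda),
\]
unique up to graded isomorphism. It does not change when a closed substack of codimension at least two is removed. If $\stY$ is regular, the $\cL_\lambda$ are line bundles, and the product comes from associative and commutative isomorphisms $\cL_\lambda\otimes\cL_\mu\simeq\cL_{\lambda+\mu}$. For a normal projective variety with finitely generated class group, this is the usual Cox ring of \cite{ADHL}.

\begin{definition}
A stack $\stY$ as above is \emph{of Mori dream type} if $\RR(\stY)$ is a finitely generated $\CC$-algebra.
\end{definition}

Every Mori dream space is of Mori dream type. The definition asks for no separatedness and allows arbitrary stabilisers.

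\begin{lemma}\label{lem:rankone}
A variety $Y$ of class rank one is a Mori dream space of Picard number one.
\end{lemma}

\begin{proof}
An ample Cartier divisor $A$ generates a subgroup of finite index in $\Cl(Y)$. So $Y$ is $\QQ$-factorial of Picard number one. The Cox ring is a finite direct sum of modules $\bigoplus_{j\in\ZZ}H^0(\OO_Y(D+jA))$ over the section ring of $A$. Each of them is finitely generated, since $\OO_Y(D)$ embeds in some $\OO_Y(kA)$.
\end{proof}

\subsection{Curves on which line bundles become proportional}

\begin{proposition}\label{prop:curves}
Let $X\subset\PP^a\times\PP^b$ be a closed subvariety and $\pi\colon X\to B$ a morphism to a projective variety. Let $\stY$ be of Mori dream type, and let $\phi\colon\stY\dashrightarrow X$ be a rational map such that $\pi\circ\phi$ is not constant.

Then there are a smooth connected projective curve $C$, a morphism $f\colon C\to X$ and integers $(k,l)\neq(0,0)$ such that $\pi\circ f$ is not constant and $f^*\OO(k,l)\simeq\OO_C$.
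\end{proposition}

\begin{proof}
By normality, $\phi$ is defined outside a closed substack of codimension at least two. Indeed, this holds on a smooth atlas, and the domain of definition commutes with smooth base change. We may therefore assume that $\stY$ is regular and that $\phi$ is a morphism.

Let $\lambda_1,\lambda_2$ be the classes of $\phi^*\OO(1,0)$ and $\phi^*\OO(0,1)$. After composing with Veronese embeddings of the two factors, we may assume that the group $\Lambda$ generated by $\lambda_1,\lambda_2$ is torsion free. The subring
\[
R=\bigoplus_{\lambda\in\Lambda}H^0(\stY,\cL_\lambda)\subseteq\RR(\stY)
\]
is finitely generated, being a Veronese subalgebra. It is a domain, because $\Lambda$ is torsion free and $\stY$ is reduced and irreducible.

The coordinates of the two factors pull back to elements $x_0,\dots,x_a\in R_{\lambda_1}$ and $y_0,\dots,y_b\in R_{\lambda_2}$. A bihomogeneous polynomial in these elements is zero in $R$ if and only if it vanishes on the image of $\phi$.

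\emph{Step 1: a positive grading.} Choose homogeneous generators $r_i$ of $R$ of degrees $\mu_i\neq0$, which is possible since $R_0=\CC$. Suppose that $\sum n_i\mu_i=0$ with $n_i\geq0$. Then $\prod r_i^{n_i}$ is a non-zero constant. So every $r_i$ with $n_i>0$ vanishes nowhere, which would force $\mu_i=0$. Hence all $n_i$ are zero.

It follows that some homomorphism $\delta\colon\Lambda\to\ZZ$ is positive on all $\mu_i$. Let $W=\Proj R$ for the resulting grading, and put $d_j=\delta(\lambda_j)\geq0$. As $\phi$ is not constant, $W$ is a projective variety of positive dimension and $(d_1,d_2)\neq(0,0)$.

\emph{Step 2: no prime of height one contains all the $x_i$.} Suppose that $\mathfrak p$ is such a prime, and say $x_0\neq0$. Then $\mathfrak p$ is minimal over $x_0R$, hence associated to $R/x_0R$. Since the grading group is torsion free, $\mathfrak p=(x_0R:g)$ for some $\Lambda$-homogeneous $g\notin x_0R$.

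Write $gx_i=x_0g_i$ with $g_i\in R$. The sections $g_i/x_i$ are defined on the open substacks $\{x_i\neq0\}$, which cover $\stY$, and they agree on overlaps. They glue to an element $h\in R$ with $g=x_0h$, a contradiction. The same argument applies to the $y_j$.

\emph{Step 3: the curve.} By Step 2, the $x_i$ and $y_j$ define a morphism $\psi\colon W^0\to X$ on an open set whose complement in $W$ has codimension at least two. The images of $\psi$ and $\phi$ have the same closure. For $N$ sufficiently divisible, $A=\OO_W(N)$ is invertible, and on $W^0$ we have
\[
\psi^*\OO(N,0)\simeq A^{\otimes d_1},\qquad \psi^*\OO(0,N)\simeq A^{\otimes d_2}.
\]
Thus $\psi^*\OO(Nd_2,-Nd_1)$ is trivial.

Choose a finite surjection $\nu\colon W\to\PP^m$ and a general point $w\in W$. Then $\nu$ is \'etale at $w$, the differential of $\pi\circ\psi$ at $w$ is non-zero, and $\nu(w)\notin\nu(W\setminus W^0)$. A general line through $\nu(w)$ misses $\nu(W\setminus W^0)$. The component through $w$ of its preimage is a complete curve in $W^0$ with a general tangent direction at $w$. We take for $C$ its normalisation, and for $f$ the map induced by $\psi$.
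\end{proof}

\section{Non-existence of Mori dream models}\label{sec:non}

In this section we show that very general complete intersections of large degree contain no curves of the kind given by Proposition~\ref{prop:curves}.

\subsection{Line bundles on curves in a complete intersection}

Let $P$ be a product of two projective spaces, of total dimension $n+h$, with $n\geq2$ and $h\geq1$. For positive integers $a_1,\dots,a_h$, let
\[
S\subset\prod_{i=1}^h\PP H^0(P,\OO(a_i,a_i))
\]
be the open set of smooth complete intersections of dimension $n$. Let $\cX\subset P\times S$ be the universal family. We use the following case of Nori's connectivity theorem.

\begin{theorem}[{\cite{Nori}; see also \cite[Thm.~8.1]{Voisin}}]\label{thm:nori}
If all $a_i$ are sufficiently large, then for every smooth morphism of varieties $T\to S$ the restriction map
\[
H^k(P\times T,\QQ)\to H^k(\cX\times_ST,\QQ)
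\]
is bijective for $k<2n$ and injective for $k=2n$.
\end{theorem}

From now on the $a_i$ are as in this theorem. We call $X=\cX_s$ \emph{very general} if $s$ lies on no proper closed subset of $S$ defined over $\overline\QQ$.

\begin{proposition}\label{prop:nori}
Let $X$ be very general and let $f\colon C\to X$ be a morphism from a smooth connected projective curve. Let $L$ be a line bundle on $P$ with $f^*L\simeq\OO_C$. Then there is a class $\gamma\in H^{2n-2}(P,\QQ)$ with
\[
\gamma|_X=f_*[C]\qquad\text{and}\qquad\gamma\cup c_1(L)=0\ \text{ in }H^{2n}(P,\QQ).
\]
\end{proposition}

\begin{proof}
The point $s$, the curve $C$, the map $f$ and a trivialisation of $f^*L$ are all defined over a finitely generated $\overline\QQ$-subalgebra $A\subset\CC$. The map $\Spec A\to S_{\overline\QQ}$ is dominant, by the assumption on $s$. After localising $A$, we may assume that this map is smooth and that the family of curves is smooth and projective.

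Extending scalars to $\CC$, we obtain a smooth morphism $T\to S$, a smooth projective family of curves $\cC\to T$, and a $T$-morphism $F\colon\cC\to\cX_T$ with $F^*L$ trivial. The inclusion $A\subset\CC$ gives a point $\tau\in T$ over which $F$ is $f$.

The map $F$ is a proper morphism of smooth varieties. So it has a class $F_*1\in H^{2n-2}(\cX_T,\QQ)$, which restricts to $f_*[C]$ over $\tau$. By the projection formula,
\[
F_*1\cup c_1(L)=F_*(F^*c_1(L))=0.
\]
By Theorem~\ref{thm:nori} in degree $2n-2$, the class $F_*1$ is the restriction of some $\Gamma\in H^{2n-2}(P\times T,\QQ)$. By the same theorem in degree $2n$, we get $\Gamma\cup c_1(L)=0$. Let $\gamma$ be the restriction of $\Gamma$ to $P\times\{\tau\}$.
\end{proof}

\subsection{Rational maps from Mori dream spaces and stacks}

\begin{theorem}\label{thm:nonexistence}
Let $X\subset P$ be very general, let $\stY$ be of Mori dream type, and let $\phi\colon\stY\dashrightarrow X$ be a rational map.
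\begin{enumerate}
\item If $P=\PP^n\times\PP^n$, then $\phi$ is constant.
\item If $P=\PP^1\times\PP^n$, so that $X$ is a hypersurface, then the image of $\phi$ lies in a fibre of $X\to\PP^1$.
\end{enumerate}
In both cases $X$ is simply connected.
\end{theorem}

\begin{proof}
The last assertion is the Lefschetz hyperplane theorem. Let $\pi$ be the identity of $X$ in case (1), and the projection to $\PP^1$ in case (2). Suppose that $\pi\circ\phi$ is not constant.

Proposition~\ref{prop:curves} gives $f\colon C\to X$ and $(k,l)\neq(0,0)$. Proposition~\ref{prop:nori} then gives $\gamma\in H^{2n-2}(P,\QQ)$ with $\gamma|_X=f_*[C]$ and
\begin{equation}\label{eq:zero}
\gamma\cup(kh_1+lh_2)=0,
\end{equation}
where $h_1,h_2$ are the two hyperplane classes.

In case (1) we have $\gamma\neq0$, because $f$ is not constant. The ring $H^*(P,\QQ)$ is $\QQ[h_1,h_2]/(h_1^{n+1},h_2^{n+1})$, which has no relations in polynomial degree $n$. This contradicts \eqref{eq:zero}.

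In case (2), write $\gamma=\alpha h_2^{n-1}+\beta h_1h_2^{n-2}$. Then $\alpha a_1=\deg f^*h_1>0$, so $\alpha\neq0$. Equation \eqref{eq:zero} reads
\[
\alpha l\,h_2^n+(\alpha k+\beta l)\,h_1h_2^{n-1}=0.
\]
The two monomials are independent in $H^{2n}(P,\QQ)$. Hence $l=0$ and then $k=0$, a contradiction.
\end{proof}

The theorem has a purely algebraic consequence.

\begin{corollary}
Let $X$ be as in Theorem~\ref{thm:nonexistence}. Then $\CC(X)$ does not embed over $\CC$ in the fraction field of any finitely generated factorial algebra $A=\bigoplus_{j\geq0}A_j$ with $A_0=\CC$.
\end{corollary}

\begin{proof}
Give a new variable $u$ degree one. The normal variety $\Proj A[u]$ is the union of $\Spec A$ and one prime divisor, so it has class rank one. An embedding of fields would give a dominant rational map from it to $X$.
\end{proof}

\begin{remark}
The condition $H^0(\OO_\stY)=\CC$ cannot be weakened to $H^0(\OO_\stY^*)=\CC^*$, the condition imposed on Mori dream spaces in \cite[\S4]{HMT}. To see this, remove from $X$ very ample prime divisors whose classes form a basis of $\Pic(X)$. The complement is affine, with trivial class group and only constant units. Its Cox ring is its coordinate ring.
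\end{remark}

\section{Existence of models of class rank one}\label{sec:existence}

In this section we give criteria, in terms of valuations, for a function field to have a model of class rank one.

\subsection{Finite covers of weighted projective spaces}

We say that a discrete valuation \emph{does not split} in a finite field extension if it has exactly one extension. Recall that a valuation of $M$ does not split in $M(\sqrt{g_1},\dots,\sqrt{g_k})$ if no non-empty product of distinct $g_i$ is a square in the completion of $M$.

Let $v$ be a discrete valuation of a field $K$, and let $N\in\ZZ^r$. The \emph{monomial extension} $v_N$ of $v$ to $K(\zeta_1,\dots,\zeta_r)$ is defined by
\[
v_N\Big(\sum a_\alpha\zeta^\alpha\Big)=\min_\alpha\big(v(a_\alpha)+N\cdot\alpha\big).
\]
For $N=0$ it is the \emph{Gauss extension}. Such a valuation remains monomial after an invertible monomial change of the variables, and after rescaling them by elements of $K^*$.

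\begin{lemma}\label{lem:affine}
Let $V$ be a normal affine variety with finite class group, and put $K=\CC(V)$. Let $L$ be a finite extension of $K(x_1,\dots,x_r)$, and let $U$ be the normalisation of $V\times\AA^r$ in $L$. Assume that
\begin{enumerate}
\item the generic fibre $U_K$ of $U\to V$ has finite class group;
\item for each prime divisor $D\subset V$, the Gauss extension of $v_D$ does not split in $L$.
\end{enumerate}
Then $\Cl(U)$ is finite.
\end{lemma}

\begin{proof}
The kernel of $\Cl(U)\to\Cl(U_K)$ is generated by the prime divisors that do not dominate $V$. Since $U\to V\times\AA^r$ is finite, each of them lies over some $D\times\AA^r$. By (2) there is only one such divisor $D_U$ for each $D$.

So $D$ pulls back to $e_DD_U$, where $e_D$ is the ramification index, and $e_D=1$ for all but finitely many $D$. The kernel is therefore generated by the image of the finite group $\Cl(V)$ and finitely many torsion classes.
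\end{proof}

\begin{lemma}\label{lem:compact}
Let $U$ be a normal variety with finite class group, and let $U\to\AA^n$ be a finite surjection. Suppose that, for some positive integer weights $w=(w_1,\dots,w_n)$ on the coordinates, the valuation $-\deg_w$ does not split in $\CC(U)$. Then the normalisation $Y$ of $\PP(1,w_1,\dots,w_n)$ in $\CC(U)$ has class rank one.
\end{lemma}

\begin{proof}
The complement of $\AA^n$ in the weighted projective space is a prime divisor, whose valuation is proportional to $-\deg_w$. Its preimage $Y\setminus U$ is therefore a single prime divisor $E$. We have an exact sequence
\[
\ZZ E\to\Cl(Y)\to\Cl(U)\to0,
\]
and $E$ is not torsion because $Y$ is projective.
\end{proof}

\subsection{Fibrations over the projective line}

Let $K=\CC(t)$. For $c\in\PP^1$ we write $v_c$ for the corresponding valuation, $\OO_c\subset K$ for its ring, and $K_c$ for the completion of $K$.

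Give a variable $T$ weight $m\geq1$, and give variables $y,z_1,\dots,z_r$ weight one, where $r\geq1$. Let $G\in K[T,y,z_1,\dots,z_r]$ be irreducible, homogeneous of weight $me$, and monic of degree $e$ in $T$. The hypersurface
\[
F=\{G=0\}\subset\PP_K(m,1,\dots,1)
\]
is finite of degree $e$ over $\PP^r_K$. Put $\zeta_i=z_i/y$ and $L=K(F)$. Then $L=K(\zeta)[T]/(G(T,1,\zeta))$.

\begin{lemma}\label{lem:deep}
Suppose that $G(T,1,0,\dots,0)$ is irreducible over $K_c$. Then there is $N_0\geq0$ such that $(v_c)_N$ does not split in $L$ whenever all $N_i\geq N_0$.
\end{lemma}

\begin{proof}
Let $K'=K[T]/(G(T,1,0,\dots,0))$. Then $K'\otimes_KK_c$ is a field of degree $e$ over $K_c$. It is totally ramified, since the residue field is $\CC$. Choose $h\in K[T]$ whose image is a uniformiser of this field.

Let $Q(\zeta;Z)\in K[\zeta][Z]$ be the characteristic polynomial of multiplication by $h$ on the free $K[\zeta]$-module $K[\zeta][T]/(G(T,1,\zeta))$. Then $Q(0;Z)$ is an Eisenstein polynomial for $v_c$. The coefficients of $Q(\zeta;Z)-Q(0;Z)$ lie in the ideal $(\zeta_1,\dots,\zeta_r)$. So they have valuation at least two for $(v_c)_N$, once all $N_i$ are large.

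For such $N$, the polynomial $Q(\zeta;Z)$ is Eisenstein for $(v_c)_N$, and it has the root $h\in L$. Thus $(v_c)_N$ is totally ramified in $L$.
\end{proof}

\begin{proposition}\label{prop:key}
Assume that $F$ is normal and that $\Cl(F)$ is finitely generated of rank one. Let $\Sigma\subset\PP^1$ be a finite set containing $\infty$ such that
\begin{enumerate}
\item for $c\notin\Sigma$, the coefficients of $G$ lie in $\OO_c$ and the reduction of $G$ at $c$ is irreducible;
\item for $c\in\Sigma$, the polynomial $G(T,1,0,\dots,0)$ is irreducible over $K_c$.
\end{enumerate}
Then $L$ is the function field of a complex variety of class rank one.
\end{proposition}

\begin{proof}
Choose $N_0$ as in Lemma~\ref{lem:deep} for all $c\in\Sigma$ at once. Put
\[
\Delta=\prod_{c\in\Sigma\setminus\{\infty\}}(t-c),\qquad\zeta_i'=\zeta_i/\Delta^{N_0},
\]
and introduce the coordinates
\[
x_i=\zeta_i'/\zeta_r'\quad(i<r),\qquad x_r=1/\zeta_r'.
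\]
Let $U$ be the normalisation of $\Spec\CC[t,x_1,\dots,x_r]$ in $L$. We first apply Lemma~\ref{lem:affine} with $V=\AA^1$.

The generic fibre of $U$ is $F\cap\{z_r\neq0\}$. Its class group is finite, because we have removed a non-zero effective divisor from $F$.

For $c\in\AA^1$, the Gauss extension of $v_c$ in the variables $x_i$ is also the Gauss extension in the variables $\zeta_i'$. If $c\in\Sigma$, it is the monomial extension with $v(\zeta_i)=N_0$ for all $i$, so it does not split by Lemma~\ref{lem:deep}. If $c\notin\Sigma$, it is the Gauss extension in the $\zeta_i$. By (1) and Gauss's lemma, the reduction of $G(T,1,\zeta)$ is irreducible of degree $e$ over $\CC(\zeta)$. So any extension to $L$ has residue degree $e$, and there is only one. Hence $\Cl(U)$ is finite.

Now choose an integer $M\geq N_0(1+\deg\Delta)$. Give $t,x_1,\dots,x_{r-1}$ weight one and $x_r$ weight $M+1$. The valuation $v=-\deg_w$ is a monomial extension of $v_\infty$, with $v(\zeta_r')=M+1$ and $v(\zeta_i')=M$ for $i<r$. Therefore
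\[
v(\zeta_i)\geq M-N_0\deg\Delta\geq N_0\qquad\text{for all }i.
\]
By Lemma~\ref{lem:deep}, $v$ does not split in $L$. We conclude by Lemma~\ref{lem:compact}.
\end{proof}

\section{Applications to rationally connected varieties}\label{sec:applications}

In this section we prove Theorem~\ref{main:higher} and then Theorem~\ref{main:three}.

\subsection{Conic bundles}

\begin{proposition}\label{prop:conic}
Let $B$ be a variety of class rank one, and let $L$ be the function field of a smooth conic over $K=\CC(B)$. Then $L$ is the function field of a variety of class rank one.
\end{proposition}

\begin{proof}
If $B$ is a curve, then $B=\PP^1$ and $L$ is rational by Tsen's theorem. So assume that $m=\dim B\geq2$. Write the conic as $aX^2+bY^2=Z^2$ with $a,b\in K^*$.

Choose a finite surjection $B\to\PP^m$, and let $H\subset B$ be the preimage of a general hyperplane. By Bertini's theorem $H$ is a prime divisor, and $a,b$ are units at its generic point. If $b$ is not a square in $K$, then $b|_H$ is not a square in $\CC(H)$. This follows from Bertini's theorem for the normalisation of $B$ in $K(\sqrt b)$. The variety $V=B\setminus H$ has finite class group and is finite over $\AA^m=\Spec\CC[x_1,\dots,x_m]$.

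Let $\eta$ be a variable, and give $x_1,\dots,x_m,\eta$ weight one. We claim that $-\deg$ has only one extension $v$ to $K(\eta)$, namely the monomial extension of $v_H$ with $v(\eta)=-1$. Indeed, any extension restricts to $v_H$ on $K$. The residue of $\eta/x_1$ is transcendental over $\CC(H)$, and this determines the extension.

If $b$ is a square, the conic has a rational point and $L\simeq K(\eta)$. Then Lemma~\ref{lem:compact} applies to $U=V\times\AA^1$.

Otherwise put $\eta=Z^2/(aX^2)\in L$. Since $a\eta=(Z/X)^2$ and $ab(\eta-1)=(bY/X)^2$, we have
\[
L=K(\eta)\big(\sqrt{a\eta},\ \sqrt{ab(\eta-1)}\big).
\]
So a valuation of $K(\eta)$ does not split in $L$ if none of
\begin{equation}\label{eq:three}
a\eta,\qquad ab(\eta-1),\qquad b\eta(\eta-1)
\end{equation}
is a square in the completion.

Let $U$ be the normalisation of $V\times\AA^1$ in $L$. Its generic fibre is the conic minus the poles of $\eta$, which has finite class group. Let $D\subset V$ be a prime divisor. Each element in \eqref{eq:three} is an element of $K^*$ times a non-constant squarefree polynomial in $\CC[\eta]$. For the Gauss extension of $v_D$, such an element either has odd valuation or, after division by a square, has a non-square residue in $\CC(D)(\eta)$. Hence $\Cl(U)$ is finite by Lemma~\ref{lem:affine}.

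Finally, consider $v$. The first two elements in \eqref{eq:three} have odd valuation. The third, divided by $\eta^2$, has residue $b|_H$, which is not a square in the purely transcendental extension $\CC(H)(\eta/x_1)$. So $v$ does not split, and Lemma~\ref{lem:compact} applies.
\end{proof}

\subsection{Fibrations in double spaces and hypersurfaces}

From now on $K=\CC(t)$.

\begin{proposition}\label{prop:double}
Let $F$ be a smooth double cover of $\PP^r_K$, branched along a hypersurface of degree $2m$ with $1\leq m\leq r$. If $F$ has Picard number one, then $K(F)$ is the function field of a complex variety of class rank one.
\end{proposition}

\begin{proof}
The variety $F$ is Fano, so its Picard group is finitely generated. Write $F=\{T^2=f\}$, where $f$ defines a smooth hypersurface.

We claim that for each $c\in\PP^1$ there is $o_c\in K_c^{r+1}$ such that $v_c(f(o_c))$ is an odd integer. Let $s$ be a uniformiser at $c$. The field $K_c$ is $C_1$ by \cite{Lang}. So the form $f(x)+sf(x')$, of degree $2m$ in $2r+2>2m$ variables, has a non-trivial zero $(x,x')$.

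If $f(x)\neq0$, then one of $f(x)$ and $f(x')$ has odd valuation. Otherwise $f$ has a non-trivial zero $p$. By smoothness there is a vector $q$ with $df_p(q)\neq0$. For $j\gg0$ we have
\[
v_c\big(f(p+s^jq)\big)=j+v_c\big(df_p(q)\big),
\]
which takes both parities. This proves the claim.

Let $\Sigma$ consist of $\infty$ and the points where $f$ has a pole or reduces to a square, possibly zero. This set is finite. By weak approximation there is $o\in K^{r+1}$ with $v_c(f(o))$ odd for all $c\in\Sigma$. Rescaling $o$ multiplies $f(o)$ by a square, so we may assume that $o$ is a primitive vector of $\CC[t]^{r+1}$.

Complete $o$ to a basis of $\CC[t]^{r+1}$, with coordinates $y,z_1,\dots,z_r$. Then $G=T^2-f$ satisfies both conditions of Proposition~\ref{prop:key}.
\end{proof}

For a vector bundle $\cE$ on $\PP^1$, we write $\PP(\cE)$ for its bundle of lines.

\begin{proposition}\label{prop:hyper}
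Let $\cE$ have rank $n+1\geq4$. Let $X\subset\PP(\cE)$ be a hypersurface all of whose fibres over $\PP^1$ are integral hypersurfaces of degree $e$, with $2\leq e\leq n$. Assume that the generic fibre $F$ is smooth of Picard number one. Then $X$ is birational to a variety of class rank one.
\end{proposition}

\begin{proof}
\emph{Step 1: lines of maximal contact.} Let $X_c\subset\PP^n$ be a smooth fibre and $p\in X_c$ a general point. In coordinates with $p=(1:0:\dots:0)$, the equation of $X_c$ is
\[
T^{e-1}g_1+T^{e-2}g_2+\dots+g_e,
\]
where $g_j$ is a form of degree $j$ in the other $n$ variables. The common zero set of $g_1,\dots,g_{e-1}$ in $\PP^{n-1}$ is non-empty, of dimension at least $n-e$.

The common zeros of $g_1,\dots,g_e$ are the lines on $X_c$ through $p$. These lines are free, as $p$ is general \cite[II.3]{KollarRC}. So they form a family of dimension $n-e-1$, which is empty if $e=n$. Consequently $g_e$ is non-zero at some common zero of $g_1,\dots,g_{e-1}$. This gives a line that meets $X_c$ only at $p$.

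The set of points of $X$ through which such a line exists in the fibre is constructible and dense. It therefore contains a smooth dense open subset $X^0\subset X$.

\emph{Step 2: a general section.} Let $u$ be a general section of $\cE(N)$, for $N\gg0$. The evaluation map from $\PP^1\times H^0(\cE(N))$ to the total space of $\cE(N)$ is smooth, and $X\setminus X^0$ has codimension at least two in $\PP(\cE)$. So $u$ vanishes nowhere, and the section of $\PP(\cE)$ that it defines misses $X\setminus X^0$. By generic smoothness, this section meets $X$ transversally. The intersection is non-empty, since its degree grows with $N$.

Let $\Sigma\subset\PP^1$ be the finite set over which the section meets $X$. Choose the coordinate $t$ so that $\infty\in\Sigma$. For each $c\in\Sigma$, choose a line $\Lambda_c\subset\PP(\cE_c)$ that meets $X_c$ only at $u(c)$.

\emph{Step 3: a family of lines.} Let $\cE_1\subset\cE$ be the line subbundle spanned by $u$. A sufficiently high twist of $\cE/\cE_1$ has a section with prescribed non-zero values over $\Sigma$. Saturating, we obtain a subbundle $\cE_2\supset\cE_1$ of rank two with $\PP(\cE_2)_c=\Lambda_c$ for all $c\in\Sigma$.

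Fix $c\in\Sigma$, and take a local basis of $\cE_2$ at $c$ whose first vector spans $\cE_1$. A local equation of $X$ restricts to a binary form
\[
b_0T^e+b_1T^{e-1}y+\dots+b_ey^e,\qquad b_j\in\OO_c.
\]
By the choice of $\Lambda_c$, the coefficient $b_e$ is a unit and all other $b_j$ vanish at $c$. Transversality gives $v_c(b_0)=1$. By Eisenstein's criterion, this form is irreducible over $K_c$.

\emph{Step 4: conclusion.} Over $\AA^1$ choose a basis of $\cE$ adapted to $\cE_1\subset\cE_2\subset\cE$, with coordinates $T,y,z_1,\dots,z_{n-1}$. Let $G$ be the equation of $X$ divided by the coefficient of $T^e$. This coefficient vanishes only on $\Sigma$, and the fibres of $X$ are integral. So condition (1) of Proposition~\ref{prop:key} holds.

The binary form $G(T,y,0,\dots,0)$ defines $F\cap\PP(\cE_2)_K$. Its irreducibility does not depend on the basis, so Step 3 gives condition (2). As $F$ is Fano, its Picard group is finitely generated, and Proposition~\ref{prop:key} applies.
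\end{proof}

\begin{corollary}\label{cor:ottem}
Let $X\subset\PP^1\times\PP^n$ be a smooth hypersurface of bidegree $(d,e)$, with $n\geq3$, $d\geq1$ and $2\leq e\leq n$. Then $X$ is birational to a variety of class rank one.
\end{corollary}

\begin{proof}
By the Lefschetz theorem, $X$ is irreducible and $\Pic(X)=\ZZ^2$. So the generic fibre is smooth of Picard number one.

Suppose that some fibre is not integral. Near it the equation of $X$ has the form $G_1G_2+sH$, where $s$ is a local parameter on $\PP^1$ and $G_1,G_2$ are forms of positive degree. Then $X$ is singular along $s=G_1=G_2=H=0$, which is non-empty as $n\geq3$. Hence all fibres are integral, and Proposition~\ref{prop:hyper} applies.
\end{proof}

\subsection{Threefolds}

\begin{theorem}\label{thm:threefolds}
Every rationally connected threefold is birational to a variety of class rank one.
\end{theorem}

\begin{proof}
By the minimal model program, we may assume that the threefold is a $\QQ$-factorial terminal Mori fibre space $X\to B$. Since $X$ is rationally connected, $\Cl(X)$ is finitely generated, and $B$ is a point, $\PP^1$ or a rational surface.

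If $B$ is a point, then $X$ itself has class rank one. If $B$ is a surface, we apply Proposition~\ref{prop:conic} with base $\PP^2$.

Let $B=\PP^1$. Terminal threefold singularities are isolated, so the generic fibre $F$ is a smooth del Pezzo surface over $K$. It has Picard number one. The set $F(K)$ is non-empty by \cite{GHS}, and Zariski dense by \cite[Thm.~IV.6.10]{KollarRC}. We distinguish cases according to the degree of $F$, using the anticanonical models of \cite[Thm.~III.3.5]{KollarRC}.

\emph{Degree at least five.} Since $F$ has a $K$-point, it is rational over $K$ by \cite[Thm.~29.4]{Manin}. So $X$ is birational to $\PP^3$.

\emph{Degree four.} The blow-up of a $K$-point lying on no line of $F_{\overline K}$ is a smooth cubic surface containing a $K$-line. Projection from this line makes it a conic bundle over $\PP^1_K$. Thus $X$ is birational to a conic bundle over $\PP^2$, and Proposition~\ref{prop:conic} applies.

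\emph{Degree three.} Let $G$ be a cubic form defining $F\subset\PP^3_K$. For each $c\in\PP^1$, choose a basis of $K^4$ and a scalar multiple of $G$ whose coefficients in that basis lie in $\OO_c$. Make this choice so that the valuation of the discriminant is minimal. For almost all $c$ we keep the standard basis and $G$ itself.

We claim that the reduction at $c$ is then non-zero and irreducible. Otherwise it is divisible by a linear form, which we may take to be the coordinate $x_0$. If $s$ is a uniformiser at $c$, then $s^{-1}G(sx_0,x_1,x_2,x_3)$ still has coefficients in $\OO_c$. The discriminant has degree $32$ in the coefficients, and a linear substitution multiplies it by the $24$th power of the determinant. So its valuation has dropped by $8$, contradicting minimality.

The $\OO_c$-lattices spanned by the chosen bases define a vector bundle $\cE$ on $\PP^1$. The closure of $F$ in $\PP(\cE)$ has integral fibres, and Proposition~\ref{prop:hyper} applies with $e=n=3$.

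\emph{Degree two.} Here $F$ is a double cover of $\PP^2_K$ branched along a smooth quartic. This is Proposition~\ref{prop:double} with $m=r=2$.

\emph{Degree one.} The surface $F\subset\PP_K(1,1,2,3)$ has an equation
\[
T^2=z^3+f_4(x,y)z+f_6(x,y).
\]
After rescaling $z$ and $T$, we may assume that $f_4$ and $f_6$ have coefficients in $\CC[t]$. Setting $y=1$ gives
\[
K(F)=\CC(t,x,z)(\sqrt g),\qquad g=z^3+f_4(x,1)z+f_6(x,1).
\]
Let $U$ be the normalisation of $\Spec\CC[t,x,z]$ in this field. Its generic fibre over $\AA^1$ is $F\cap\{y\neq0\}$, which has finite class group. For every $c\in\AA^1$, the reduction of $g$ is a monic cubic in $z$, and so is not a square. Hence $\Cl(U)$ is finite by Lemma~\ref{lem:affine}.

Give $t,x,z$ the weights $1,1,N$, with $N$ large and odd. Then $g$ has odd degree $3N$, so $-\deg_w$ ramifies in $K(F)$. Lemma~\ref{lem:compact} finishes the proof.
\end{proof}

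\begin{remark}
The models in Theorem~\ref{thm:threefolds} cannot always be chosen with canonical singularities. A uniruled variety of class rank one with canonical singularities has ample anticanonical divisor, and so is of Fano type. By \cite{Krylov}, some rationally connected threefolds have no such model.
\end{remark}

\end{document}
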